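\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage[parfill]{parskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{DS}{Davenport--Schinzel Bound}
\newtheorem*{TL}{Tripod Lemma}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{clm}{Claim}
\newenvironment{pf}{\par\emph{Proof.}}{\hfill$\triangle$\par}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title{Polynomial upper and lower bounds on longest-path and longest-cycle transversals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gallai number $\Gal(G)$ of a connected $n$-vertex graph $G$ is the least number of vertices needed to hit all its longest paths. Kierstead and Ren showed that $\Gal(G)\le5n^{2/3}$, and Norin, Steiner, Thomass\'e and Wollan lowered this to $\sqrt{8n}$. We prove that $\Gal(G)=O(n^{7/16}\log^2n)$. Walther and Zamfirescu asked whether the Gallai number is bounded. We show that it is not: for an absolute constant $\varepsilon>0$, there are arbitrarily large connected graphs with $\Gal(G)\ge n^{\varepsilon}$. Both results also hold for longest cycles in $2$-connected graphs.
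\end{abstract}

\section{Introduction}
We write $|G|$ and $\|G\|$ for the numbers of vertices and edges of a graph $G$. A \emph{transversal} of a family of subgraphs is a vertex set that meets each of them. For connected $G$, the \emph{Gallai number} $\Gal(G)$ is the minimum size of a transversal of the longest paths. These paths pairwise intersect, and Gallai \cite{Gal} asked whether a single vertex always suffices. Walther \cite{Wal} showed that two may be needed, and Gr\"unbaum \cite{Gru} that three may be needed. To our knowledge, no larger value has been exhibited since. Walther and Zamfirescu \cite{Zam} asked whether any constant bounds the Gallai number. The same question arises for longest cycles in $2$-connected graphs; see \cite{NSTW,BCPS}.

Now let $n=|G|$. After a linear upper bound by Rautenbach and Sereni \cite{RS}, Long, Milans and Munaro \cite{LMM} obtained $\Gal(G)\le8n^{3/4}$, and Kierstead and Ren \cite{KR} obtained $\Gal(G)\le5n^{2/3}$. The last two papers treat pairwise intersecting maximum subdivisions of a multigraph $M$, with paths and cycles as the main examples. For these two examples the best previous bound is due to Norin, Steiner, Thomass\'e and Wollan.

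\begin{theorem}[\cite{NSTW}]
The longest paths of a connected $n$-vertex graph have a transversal of size at most $\sqrt{8n}$. So do the longest cycles of a $2$-connected $n$-vertex graph.
\end{theorem}

Buci\'c, Christoph, Pokrovskiy and Steiner \cite{BCPS} proved the related bound $\Gal(G)\le\ell^{1/2+o(1)}$, where $\ell$ is the maximum length of a path. Our first result brings the exponent of $n$ below $1/2$.

\begin{theorem}\label{Main}
Let $\mathcal L$ be a pairwise intersecting family of paths in an $n$-vertex graph $G$, each of which is a longest path between its ends. Then $\mathcal L$ has a transversal of size $O(n^{7/16}\log^2n)$. In particular, $\Gal(G)=O(n^{7/16}\log^2n)$ if $G$ is connected.
\end{theorem}

Deleting an edge from a longest cycle leaves a longest path between its ends. So the same bound holds for longest cycles whenever they pairwise intersect, as they do in $2$-connected graphs. Our second result answers the question of Walther and Zamfirescu, and shows that the exponent cannot be brought arbitrarily close to $0$.

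\begin{theorem}\label{Lower}
There is a constant $c$ such that, for all large $k$, some connected graph $G$ with $|G|\le k^c$ has $\Gal(G)>k$. Likewise, in some $2$-connected graph on at most $k^c$ vertices, every set of $k$ vertices is avoided by a longest cycle.
\end{theorem}

\begin{notation}
Let $[p]=\{1,\dots,p\}$. The subpath of a path $P$ between $x$ and $y$ is $xPy$. To \emph{delete} a subpath is to delete its edges and inner vertices. An $A,B$-\emph{path} meets $A$ only in its first vertex and $B$ only in its last, and an $A,B$-\emph{connector} is a set of disjoint $A,B$-paths. We identify subgraphs with their vertex sets when convenient. All implicit constants are absolute.
\end{notation}

Besides textbook results, such as the theorems of Menger, K\H{o}nig and Erd\H{o}s--Szekeres, we use the following two.

\begin{DS}[\cite{Sze}]
Fix $s$. If a sequence over $N\ge2$ symbols has no two equal consecutive terms and no alternating subsequence $abab\dots$ of length $s$ with $a\ne b$, then its length is $O(N\log N)$.
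\end{DS}

\begin{TL}[{\cite[Lemma 11]{NSTW}}]
Let $H$ be a $2$-connected cubic graph, and let $e$ be an edge of a cycle $C\subseteq H$. If the vertices off $C$ form an independent set of size $q$, then some cycle through $e$ contains at least $0.15q^{0.8}$ of them.
\end{TL}

\section{Small transversals of $\mathcal L$}
This section contains the proof of Theorem~\ref{Main}. Fix $G$ and $\mathcal L$, with $n$ large, and let $\tau$ be the minimum size of a transversal. As in \cite{LMM,KR,NSTW}, we study a cycle $C$ avoided by some $L\in\mathcal L$. A detour along the longer arc of $C$ shows:
\begin{equation}\label{far}
\text{two disjoint $C,L$-paths end more than $|C|/2$ apart on $L$.}
\end{equation}
The main new step, Lemma~\ref{sep}, separates the subpaths of $L$ that follow these ends by a small vertex set. We then find another member of $\mathcal L$ that avoids part of this set, and show that it avoids a cycle longer than $C$.

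We measure sets by a rank function of the kind used for tangles \cite{GMX}. If $|S|<\tau$, exactly one component $\beta(S)$ of $G-S$ contains members of $\mathcal L$. The \emph{rank} $\rho(X)$ is the least size of such a set $S$ with $X\cap\beta(S)=\emptyset$, or $\tau$ if there is none.

\begin{lemma}\label{rank}
Rank is monotone and subadditive, $\rho(X)\le|X|$, and members of $\mathcal L$ have rank $\tau$. Every set of rank less than $\tau$ is avoided by a member of $\mathcal L$. No set of rank less than $m:=\min\{\rho(X),\rho(Y)\}$ separates $X$ from $Y$, so there is an $X,Y$-connector of size $m$.
\end{lemma}
\begin{proof}
Subadditivity follows from $\beta(S\cup S')\subseteq\beta(S)\cap\beta(S')$. Each $\beta(S)$ contains a member of $\mathcal L$ and meets every member. If $|S|<m$, then $\beta(S)$ meets both $X$ and $Y$, so no set disjoint from $\beta(S)$ separates them. The rest follows from the definition and Menger's Theorem.
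\end{proof}

Put $K:=10^6$. An $r$-\emph{dumbbell} is a path partitioned into three consecutive subpaths, a \emph{tail}, the \emph{core} and another tail, of ranks $Kr$, $r$ and $Kr$. Adding a vertex raises rank by at most one, so every path of rank at least $3Kr$ contains an $r$-dumbbell.

\begin{lemma}\label{cycle}
Let $t\ge1000$ disjoint $r$-dumbbells be given, together with a set $U$ of at most $r$ vertices outside them. Put $\sigma:=\lceil n/(tr)\rceil$. Then some cycle in $G-U$ contains a core, and is covered by $O(\log n)$ of the dumbbells and $O(\log n)$ paths that avoid all the dumbbells and have at most $\sigma$ vertices each.
\end{lemma}
\begin{proof}
Delete $U$ and the cores, and grow a breadth-first forest to depth $\sigma$ from the vertices of the tails. The \emph{territory} of a tail consists of the trees rooted in it. Contracting each territory and each core gives a graph $\Gamma$ on $3t$ nodes. Call a territory \emph{big} if it has more than $100n/t$ vertices. Fewer than $t/100$ are big.

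Let $\Delta$ be a component of $\Gamma$ minus the cores that has fewer than $1000$ territories, none of them big. We claim that $\Delta$ is adjacent to at least $1000$ cores. For some $j\in[\sigma]$, its territories have at most $10^5r$ vertices of depth $j$. These vertices, $U$ and the adjacent cores separate a tail in $\Delta$ from a tail outside $\Delta$. If the claim failed, this separator would have rank less than $Kr$, contrary to Lemma~\ref{rank}.

Select each core independently with probability $1/2$, and remove the selected cores from $\Gamma$. Every remaining component contains a territory. Call a component \emph{small} if it has fewer than $200$ nodes. By the claim, a given territory lies in a small component without big territories with probability less than $1/200$. So at most $t/50$ small components are expected. Partition every other component into connected pieces with at least $200$ nodes and diameter at most $600$. To do this, take a maximal family of disjoint connected $200$-sets and attach each leftover component to an adjacent one. Counting small components as pieces, we expect at most $t/25$ pieces and $t/2$ selected cores.

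Fix an outcome with at least twice as many selected cores as pieces. Regard each selected core as an edge between the pieces containing its tails. This multigraph has average degree at least $4$, so it has a cycle, possibly a loop, of length $O(\log n)$. Lift it to $\Gamma$ and then to $G$, traversing its selected cores in full.
\end{proof}

The next proof uses rotations in the manner of P\'osa \cite{Posa}, and a closure process related to Woodall's Hopping Lemma \cite{Woo}.

\begin{lemma}\label{sep}
Let $L\in\mathcal L$ avoid a cycle $C$ of length $g\ge1000$, and put $\delta:=\lfloor g/100\rfloor$. Let $\{T_i=c_i\dots a_i:i\in[p]\}$ be a $C,L$-connector, where $a_1,\dots,a_p$ occur in order on $L$ and all $c_i$ lie on an arc of length at most $g/2$. Suppose at least $\delta$ vertices follow $a_p$, and let $I_i$ be the subpath formed by the $\delta$ vertices after $a_i$. Then there is a set $Z$ of $O(n\log n/g)$ vertices such that the $I_i$ lie in distinct components of $G-Z$.
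\end{lemma}
\begin{proof}
Join the ends of $L$ by a new edge $e$. No cycle of $G+e$ through $e$ has more than $|L|$ vertices. Let $x_i$ be the first vertex of $I_i$. The \emph{long ear} from $a_i$ to $a_j$ consists of $T_i$, a longer arc of $C$, and $T_j$.

Let $B:=C\cup L\cup\bigcup T_i$. A \emph{bridge} is a path with two distinct ends in $B$ and no edge or inner vertex in $B$. By \eqref{far}, $p=O(n/g)$. So we can partition $L-\bigcup(I_i\cup\{a_i\})$ and the interiors of the $T_i$ into $N=O(n/g)$ subpaths with at most $\delta$ vertices each, called \emph{blocks}. For $i\in[p]$ and $t=0,\dots,\delta$, define recursively:
\begin{itemize}
\item $F^i_t$ is the set of edges of all subpaths $R$ of blocks such that $1\le\|R\|\le t$ and both ends of $R$ are in $Y^i_{t-\|R\|}$. We call $R$ a \emph{witness} for its edges.
\item $W^i_t$ consists of $I_i$ and the vertices incident with two edges of $F^i_t$.
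\item $Y^i_t$ is the set of vertices of $B-I_i$ joined to $W^i_t$ by a bridge.
\item $O^i_t$ is the union of the components of $G-B$ adjacent to $W^i_t$.
\end{itemize}
These sets increase with $t$. If a block $J$ meets $Y^i_t$, its $(i,t)$-\emph{hull} is the least subpath containing $J\cap Y^i_t$. It contains all edges of $F^i_t$ in $J$. We temporarily allow \emph{virtual edges} $x_iy$ with $y\in Y^i_t$.

\begin{clm}\label{real}
Let $Q$ be a cycle, possibly using virtual edges, that contains $e$, $I_i$ and a virtual edge $x_iy$ with $y\in Y^i_t$. Suppose that $Q$ avoids $O^i_t$, and that in each block it either contains all edges of $F^i_t$ or avoids the $(i,t)$-hull. Then $Q$ can be rerouted to omit $x_iy$, losing at most $t+\delta$ vertices. All other deleted edges lie in $F^i_t\cup I_i$, and all new edges lie in $G$. New vertices lie in $O^i_t$ or in $(i,t)$-hulls having an edge of $F^i_t$ outside $Q$.
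\end{clm}
\begin{pf}
Drop the superscript $i$ and use induction on $t$. We may assume $t$ is least with $y\in Y_t$. Let $P:=Q-x_iy$, and take a bridge $A$ from $y$ to some $v\in W_t$. By minimality, $A$ avoids $O_{t'}$ for all $t'<t$. If $v\in I_i$, use the cycle $vPy\cup A$. Otherwise $v$ lies in a block $J$.

Suppose $Q$ avoids the hull in $J$. Let $t'$ be least such that $J$ contains some $y'\in Y_{t'}$. Then $t'<t$, and $F_{t'}$ has no edge in $J$. Extend $P$ by $A$ and $vJy'$, add the virtual edge $x_iy'$, and apply induction.

Otherwise $Q$ contains all edges of $F_t$ in $J$. Let $f$ be the edge of $P$ leaving $v$ towards $y$. Take $s$ least with $f\in F_s$, let $R$ be a witness, and put $t':=s-\|R\|$. Follow $R$ from $v$ through $f$ to the next vertex $y'\in Y_{t'}$. No edge of $vPy'$ is in $F_{t'}$, since its witness would miss $f$ and so have an end strictly between $v$ and $y'$. The path $x_iPv\cup A\cup yPy'$ loses fewer than $t-t'$ vertices of $P$. Add $x_iy'$ and apply induction.
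\end{pf}

\begin{clm}\label{land}
The set $Y^i_t$ avoids $C-c_i$, and avoids $T_j-a_j$ and $I_j$ for $j\ne i$.
\end{clm}
\begin{pf}
Take a counterexample $y$ with $t$ least. Then $F^i_t$ lies in $L\cup T_i$. If $y\notin L$, replace $a_ix_i$ in $L+e$ by the virtual edge $x_iy$ and an $a_i,y$-path in $B$ that uses $T_i$ and at least half of $C$, and meets $L$ only in $a_i$. If $y\in I_j$, delete $a_ix_i$ and $a_jLy$, and add $x_iy$ and the long ear from $a_i$ to $a_j$. Either cycle has at least $|L|+g/2-\delta$ vertices, so Claim~\ref{real} gives a contradiction.
\end{pf}

Suppose a block $J\subseteq L$, $a_i$ and $a_j$ occur in this cyclic order on $L+e$. An \emph{inversion} of \emph{weight} $s+t$ is a pair $y\in J\cap Y^i_s$, $y'\in J\cap Y^j_t$ with $y$ strictly before $y'$.

\begin{clm}\label{order}
There are no inversions. For $i\ne j$, we have $F^i_s\cap F^j_t=\emptyset=O^i_s\cap O^j_t$.
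\end{clm}
\begin{pf}
We first show that if either intersection is nonempty, there is an inversion of weight less than $s+t$. An edge of $F^i_s\cap F^j_t$ lies on $L$ by Claim~\ref{land}. The first end of each of its two witnesses precedes the last end of the other, and one of these two pairs is an inversion. Now suppose there is no such edge, but $O^i_s$ meets $O^j_t$. Then some $v\in W^j_t$ is in $Y^i_s$. By Claim~\ref{land}, $v$ lies in a block of $L$. This block has vertices of $Y^j_{t-1}$ on both sides of $v$, and one of them forms an inversion with $v$.

Now take an inversion $y,y'$ of least weight $s+t$. Both intersections are then empty. Also $yLy'$ has no edge of $F^i_s\cup F^j_t$, since an end of its witness could replace $y$ or $y'$ and lower the weight. Delete $a_ix_i$, $a_jx_j$ and $yLy'$ from $L+e$. Add $x_iy$, $x_jy'$ and the long ear from $a_i$ to $a_j$. The result is a single cycle. Two applications of Claim~\ref{real} leave at least $|L|+g/2-5\delta$ vertices, a contradiction.
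\end{pf}

So the hulls in a block of $L$ occur in reverse cyclic order of their indices, and hulls with different indices share at most an end. By Claim~\ref{land}, a block of $T_i$ has hulls only for the index $i$.

A subpath of a block between consecutive vertices of $Y^i_t$ has either all or none of its edges in $F^i_t$. If it has none, call it an $(i,t)$-\emph{gap}. A gap of length $d$ charges $1/d$ to each of its edges. An edge is charged for only one $i$. If it is last charged at time $t^*$, then any gap containing it at time $t$ has length greater than $t^*-t$, since otherwise the edge would be in $F^i_{t^*}$. Thus each edge receives total charge $O(\log n)$, and there are $O(n\log n)$ gaps in all. For each $i$, fix a time $t_i$ with fewest gaps. These times have $O(N\log n)$ gaps altogether. From now on, \emph{hull $i$} means an $(i,t_i)$-hull.

\begin{clm}\label{hulls}
Only $O(N\log n)$ vertices are ends of hulls.
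\end{clm}
\begin{pf}
In each block of $L$ choose a maximal family of disjoint hulls. The hulls meeting a chosen one have at most four ends in total, so it suffices to count chosen hulls. For $i=1,\dots,p$ in turn, list the blocks in which hull $i$ was chosen. Deleting at most $p$ terms removes equal neighbors. By the Davenport--Schinzel Bound, we are done unless two blocks alternate in a subsequence of length $200$.

Every third term of that subsequence gives an alternation with strictly increasing indices. For $20$ consecutive terms of it, the vertices $a_i$ lie in one component of $L$ minus the two blocks. Name the blocks so that these vertices, $J$ and $J'$ are in cyclic order. Taking every third term again, we get three successive pairs $J,J'$. In two of these pairs, the two vertices $c_i$ have the same order on the given arc of $C$. Rename the four indices $1<2<3<4$, so that hulls $1,3$ are chosen in $J$ and hulls $2,4$ in $J'$.

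Let $y_3Ly_1$ be the subpath of $J$ between hulls $3$ and $1$, and $y_4Ly_2$ the subpath of $J'$ between hulls $4$ and $2$. Delete both from $L+e$, and replace $a_ix_i$ by the virtual edge $x_iy_i$ for $i\in[4]$. The result consists of an $a_1,a_3$-path and an $a_2,a_4$-path. Of $c_1,\dots,c_4$, the outer two on the arc have indices of different parity. Join the corresponding $a_i$ by the long ear, going around outside the arc. Join the other two through their paths $T_i$ and the arc. We obtain a single cycle $Q$ with at least $|L|+g/2-2\delta$ vertices.

Because of the terms we skipped, hull $2$ in $J$ and hull $3$ in $J'$, if they exist, lie strictly inside the deleted subpaths. So $Q$ avoids them. It contains the edges of all other hulls with indices in $[4]$. By Claim~\ref{order}, we may apply Claim~\ref{real} four times in succession. This loses at most $8\delta$ vertices, a contradiction.
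\end{pf}

Let $Z$ consist of all sets $Y^i_{t_i}\smallsetminus W^i_{t_i}$ and the neighbors of the $I_i$ on $L$. A vertex of $Y^i_{t_i}\smallsetminus W^i_{t_i}$ is $c_i$, some $a_j$, an end of a hull or an end of a gap. Thus $|Z|=O(N\log n)$, and $Z$ avoids every $I_j$. The set $W^i_{t_i}\cup O^i_{t_i}$ contains $I_i$, avoids the other $I_j$, and has all its outside neighbors in $Z$.
\end{proof}

For the rest of this section put
\[
k:=\lceil n^{7/16}\log n\rceil,\qquad D:=n/k^2,\qquad w:=\lceil n^{1/100}\rceil,\qquad\theta:=500.
\]
Note that $k\ge n^{1/16}D^3$. The last lemma merges disjoint cycles along pairs of connecting paths; see \cite{MZ} for related arguments.

\begin{lemma}\label{merge}
Suppose $2^\theta k\le r=O(k)$, and there are $\Omega(k/w)$ disjoint $r$-dumbbells whose cores have at least $\delta$ vertices each. Then some cycle $C$ has $|C|\ge\theta\delta/2$ and $k\le\rho(C)=O(k\log n)$.
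\end{lemma}
\begin{proof}
Apply Lemma~\ref{cycle} repeatedly. Each time, discard the dumbbells used, and add the other $O(Dw\log n)$ vertices of the cycle to $U$. We get $\Omega(k/(Dw\log n))$ cycles while $|U|\le r$ and half the dumbbells remain. A cycle meets earlier ones only in the vertices that it adds to $U$, and each of these lies on at most one earlier cycle. So $\Omega(k/(Dw\log n)^2)$ of the cycles are disjoint. This exceeds $m\theta$, where $m:=2\lceil D\rceil$. We consider only these disjoint cycles.

Let $p$ be a large constant. Call two cycles \emph{related} if they have a connector of size $p$ with at most $4pk$ vertices. Suppose some $m$ cycles are pairwise unrelated. Each has a connector of size $2k$ to another, in which fewer than $p$ paths have at most $k$ vertices. So from each cycle there start $k$ disjoint paths with $k$ vertices each. Two of these $m$ systems share at least $2pk$ vertices, since $mk^2-m^2pk>n$. By K\H{o}nig's Theorem, $2p$ paths of one system can be matched to paths of the other that they meet. This gives $2p$ walks between the two cycles, with each vertex on at most two of them. By Menger's Theorem the cycles are related, a contradiction.

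Hence the relation contains a tree on $\theta$ cycles. Let $H$ be the union of these cycles and the corresponding connectors. Then $\rho(H)=O(k\log n)$. \emph{Mark} the vertex set of each cycle, and the set of ends of each connector on each of its two cycles. Fewer than $3\theta$ sets are marked. Starting from one cycle, we merge in the others one at a time. After $j$ steps we will have a cycle $C\subseteq H$ of rank at least $r/2^j$ that avoids the unmerged cycles, and misses at most a fraction $j/(2\theta)$ of each marked set on the merged cycles.

Some tree edge joins a merged cycle to an unmerged one. So $H$ has a connector of size at least $p/2$ from $C$ to the union of the unmerged cycles, and at least $p/(2\theta)$ of its paths end on one cycle $C'$. By the Erd\H{o}s--Szekeres Theorem, $20\theta^2$ of them have their ends in the same order on $C$ and $C'$, up to reversal. Pairing them consecutively gives $10\theta^2$ merged cycles, and each vertex of $C\cup C'$ is missed by at most one of these. So at most one has rank less than $\rho(C)/2$, and fewer than $2\theta$ lose more than a fraction $1/(2\theta)$ of any given marked set. One of the others completes the step.
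\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Put $r:=2^\theta k$, $r':=3Kr$ and $R:=K'k\log n$, where $K'$ is a large constant. Assume for a contradiction that $\tau>200R$.

A \emph{configuration} $(C,C_0,j)$ consists of cycles $C,C_0$ and an integer $j\ge0$ such that some member of $\mathcal L$ avoids $C\cup C_0$, and
\[
\rho(C\cap C_0)\ge k/2^j,\qquad\rho(C_0)\le(j+1)R.
\]
Its \emph{value} is $|C|(4/w)^j$. A member of $\mathcal L$ contains $1000$ disjoint $r$-dumbbells. Extend them to a maximal disjoint family, so that every path avoiding the family has rank less than $3Kr$. Lemma~\ref{cycle} then gives a cycle $C$ with $r\le\rho(C)\le R$. Thus $(C,C,0)$ is a configuration of value at least $k$.

Choose a configuration $(C,C_0,j)$ of maximum value, avoided by $L\in\mathcal L$. Then $g:=|C|\ge k$ and $j\le100$. Take a $(C\cap C_0),L$-connector of size $\Theta(k)$. Each of its paths has a final segment $T_i$ that is a $C,L$-path, and a final segment $T_i^0$ that is a $C_0,L$-path. Keep at least half of them, so that the $T_i$ start on an arc of length at most $g/2$, and then discard the one that ends last on $L$. By \eqref{far}, Lemma~\ref{sep} applies to the remaining $p=\Theta(k)$ paths. We use its notation.

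\begin{clm}\label{high}
At least half of the paths $I_i$ have rank at least $r'$.
\end{clm}
\begin{pf}
Each path $E_i:=T_i^0\cup a_iLa_{i+w}\cup T^0_{i+w}$ has rank greater than $R$. Otherwise, close it to a cycle $C'$ by an arc of $C_0$ of rank at least $\rho(C_0)/2$. Then $|C'|\ge wg/2$ by \eqref{far}, so $(C',C',j+1)$ is a configuration of larger value.

If the claim fails, choose $\Omega(k/w)$ indices $i$ with $\rho(I_i)<r'$ that are more than $2w+2$ away from each other and from $1$ and $p$. One of the three parts of $E_{i+1}$ has rank at least $R/3$. So $I_i$ extends forwards, along $L$ and $E_{i+1}$, by a path of rank at least $R/3$. It extends backwards in the same way along $L$ and $E_{i-1-w}$. Thus these $I_i$ lie in the cores of disjoint $r'$-dumbbells. Lemma~\ref{merge} yields a configuration $(C',C',0)$ with $|C'|\ge250\delta>g$, a contradiction.
\end{pf}

Let $Z$ be given by Lemma~\ref{sep}, and let $A_i$ be the component of $G-Z$ containing $I_i$. By Claim~\ref{high}, we can keep $\Theta(k)$ indices, and at most $k$, for which $|A_i|=O(kD)$ and $I_i$ contains an $r$-dumbbell. Let $M_i$ be its core. As $Z$ separates these cores, Lemma~\ref{rank} gives an $M_i,Z$-connector of size $k$. Call its paths \emph{legs} and their ends in $Z$ \emph{hubs}.

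There are $\Theta(k^2)$ legs and $O(n\log n/g)$ hubs. So for some $d=\Theta(g/(D\log n))$, at least $4/5$ of the legs are \emph{good}: they have $O(D)$ vertices, and at least $d$ legs end at their hub. At least half of the cores then have at least $k/2$ good legs. Lemma~\ref{cycle} gives a cycle $C_1$ of rank at most $R$ that contains such a core $M$ and meets only $O(D\log n)$ of the $A_i$.

Shorten each good leg of $M$ so that it starts at its last vertex on $C_1$, and call the result a \emph{stem}. Partition $C_1$ into two paths of rank at least $k$. At least $k/4$ stems start on one of them, say $P$. Let $Z'$ be the set of their hubs. Since $D\log n=o(d)$, for each $z\in Z'$ we can retain exactly $\lceil d/2\rceil$ legs that end at $z$ and come from components $A_i$ avoiding $C_1$. Discard all other legs.

Choose $h=\Theta(kD\log n)$ with $h\ge2n/k+|Z|+1$, and put
\[
b:=\lfloor kd/(200h)\rfloor=\Theta\bigl(g/(D\log n)^2\bigr).
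\]
Along each core, group the retained legs into \emph{batches} of $5b$ consecutive legs, leaving fewer than $5b$ over. There are at least $kd/(40b)-k\ge4h$ batches. Sample each hub of $Z'$ independently with probability $1/D$. As $\log n=o(b/D)$, Chernoff's bound gives an outcome with $O(k/D)$ sampled hubs in which each consecutive fifth of each batch has at least $b/(2D)$ sampled hubs. The stems of the sampled hubs have $O(k)$ vertices in total. So some $L'\in\mathcal L$ avoids both them and $C_1$.

The \emph{tree} of a batch consists of the subpath of the core spanned by the batch, together with those of its legs whose hubs are sampled. These trees are disjoint outside $Z$.

\begin{clm}\label{free}
The path $L'$ meets at most $h$ trees.
\end{clm}
\begin{pf}
In each tree that $L'$ meets, choose a path from a sampled hub to $L'$. The ends of these paths on $L'$ are distinct. Consider two consecutive ends. If they come from different hubs, then adding the stems gives disjoint $C_1,L'$-paths, so the ends are more than $k/2$ apart by \eqref{far}. If they come from the same hub, then they lie in different components of $G-Z$, so $L'$ has a vertex of $Z$ between them. Hence there are at most $2n/k+|Z|+1$ ends.
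\end{pf}

Choose a maximal family of batches whose trees avoid $L'$, each with three sampled hubs taken from its first, third and last fifths, so that all these hubs are distinct. Let $q$ be its size. Every other batch whose tree avoids $L'$ has at least $b/(2D)$ legs ending at the $3q$ hubs used. So $3h-q\le6qdD/b$, and $q=\Omega(k/D)$.

In each chosen batch, the three legs, their stems and the subpath of the core joining them form a subdivided claw. These claws are disjoint and meet $C_1$ exactly in their leaves, which lie on $P$. Every path between two leaves of a claw has at least $b$ vertices. Suppress the vertices of degree two in the union of $C_1$ and the claws. Apply the Tripod Lemma to the edge containing $C_1-P$. We get a cycle $C'\supseteq C_1-P$ that avoids $L'$ and satisfies
\[
|C'|\ge0.15q^{0.8}b=\Omega\!\left(\frac{g\,k^{0.8}}{D^{2.8}\log^2n}\right)=\Omega(g\log^4n).
\]
Thus $(C',C_1,0)$ is a configuration of value greater than $g$. This contradiction shows that $\tau\le200R=O(n^{7/16}\log^2n)$.
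\end{proof}

\section{Graphs without small transversals}
We now prove Theorem~\ref{Lower}, and then mention what remains open. Notation from Section~2 is no longer in force.

Our graph consists of a graph $F$ that simulates a Boolean formula, and of additional vertices called hubs. A nearly spanning path must encode a solution, called a plan. The plan names $k$ vertices of $F$, and occupies the hubs so completely that the path cannot visit those vertices. Conversely, any $k$ vertices can be named. The gadgets for variables and clauses are of the kind familiar from NP-completeness proofs for Hamiltonicity. Making many copies of a variable agree along an expander is an idea of Papadimitriou and Yannakakis \cite{PY}.

\begin{proof}[Proof of Theorem~\ref{Lower}]
Put $h:=k^3$, $t:=k^4$ and $s:=k^{13}$. We will fix $b=k^{O(1)}$ and then $a=O(\log k)$. Until then our estimates use only $a\le k$. The elements of $U:=\mathbb Z_7^a$ are \emph{cells}. Two cells are \emph{adjacent} if they differ in exactly one coordinate. This graph is $6a$-regular with second eigenvalue $6a-7$, so at least $|A|$ edges leave any set $A$ of at most half the cells.

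\emph{Duties.} The \emph{hubs} are the elements of $Z:=[h]\times U$. The hub $(j,w)$ has \emph{class} $j$ and \emph{position} $w$. For each \emph{layer} $i\in[h]$ and class $j$, we will choose a \emph{shift} $d_{ij}\in U$. The \emph{home} of $(j,w)$ in layer $i$ is the cell $w-d_{ij}$. In layer $i$, each cell $u$ has the following \emph{duties}:
\begin{itemize}
\item a \emph{loop} for each hub with home $u$;
\item a \emph{link} for each pair of hubs of classes $j<j'$, where the first has home $u$ and the second has home equal or adjacent to $u$;
\item one \emph{terminal}.
\end{itemize}
Over all layers, a cell has $q\le k^{11}$ duties.

\emph{The formula.} Each duty has $s$ \emph{units}. A unit has $b$ Boolean variables, which include a \emph{flag} and a \emph{register} of $k^6$ bits. For each nonempty clause $\gamma$ of at most three literals on these variables, the unit also has a new variable $x_\gamma$, called a \emph{switch}, and the clause $\gamma\vee x_\gamma$. For any two units in equal or adjacent cells, add two-literal clauses saying that their registers agree. Finally, replace each variable by a sequence of copies, one for each occurrence, with two clauses making consecutive copies equal. Now each variable occurs at most five times.

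\emph{The graph $F_0$.} For each variable take a $30$-cycle, called its \emph{junction}, and name its two perfect matchings \emph{true} and \emph{false}. For each occurrence of the variable, choose an edge in the matching that makes the literal false. Choose also a true edge, called \emph{spare}. We take these edges disjoint, with no edge of the junction joining two of them. For each clause, join the edges chosen for its literals into a cycle by new edges, called \emph{wires}.

For each layer and cell take a \emph{ring}: a cyclic sequence of $4$-cycles, called \emph{free junctions}, with a wire between consecutive ones. Wire each unwired vertex of a variable's junction to the ring of its layer and cell. Join any two rings in equal or adjacent cells by two wires. Each ring receives an even number of these wires, so we can choose the ring lengths and the wires so that every junction vertex lies on exactly one wire.

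Subdivide each wire so that it consists of six disjoint paths with $k+3$ vertices each, called \emph{rods}, and five edges joining consecutive rods. We regard each of these five edges as a junction too. This gives $F_0$, whose vertex set is partitioned by the rods. We make all choices invariant under translation by $U$.

The three rods nearest an end of a wire \emph{belong} to the junction at that end, and inherit its layer, its cell and its duty, if any. Two rods are adjacent if they meet a common junction. In this proof the \emph{distance} between two vertices means the distance between their rods in this sense. \emph{Close} means at distance at most one.

\emph{Spokes.} For each duty, fix one copy of the flag of its first unit, and call the spare edge of that copy the \emph{duty edge}. For a loop, join both ends of the duty edge to its hub. For a link, join one end to each of its two hubs. Such an edge has \emph{label} $(i,j)$, where $i$ is the layer and $j$ is the class of the hub. Next, for each $U$-orbit $o$ of vertices of $F_0$ and each $c\in[h]$, take another shift $d_{oc}$. Join each vertex of $o$, in layer $i$ and cell $u$ say, to the hub $(i,u+d_{oc})$. These edges are \emph{ordinary} and have label $(o,c)$. All edges at hubs are called \emph{spokes}, and a spoke is located at its end in $F_0$.

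A spoke with label $\sigma$ at a hub with position $w$ is located in a cell equal or adjacent to $w-d_\sigma$. We require the following of the shifts.
\begin{itemize}
\item[(G)] If integers $m_\sigma$ satisfy $1\le\sum|m_\sigma|\le6$, then $\sum m_\sigma d_\sigma$ has more than $20$ nonzero coordinates.
\end{itemize}
There are $\nu=k^{O(1)}$ shifts. Random shifts fail (G) with probability at most $(2\nu+1)^6(7a)^{20}7^{-a}$, which is less than one if $a$ is a large multiple of $\log k$.

\emph{Plans.} A \emph{plan} consists of a layer $i$ and four sets of size at most $t$: a set $X\subseteq V(F_0)$, a set $Z_0\subseteq Z$, a set $\Lambda$ of pairs of hubs, and a set $\Pi$ of hub--vertex pairs, called \emph{pins}. View $\Lambda$ as a graph on $Z$. Let $Z_1$ be the set of its vertices of degree one, and put $T:=Z_0\cup Z_1$. A vertex of $F_0$ is \emph{saturated} if it lies on at least two pins.

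The \emph{active} duties of a plan are the following duties of layer $i$: the links whose hubs form a pair in $\Lambda$, the loops of hubs that are isolated in $\Lambda$ and not in $Z_0$, and the terminal in cell $0$. Every plan has at least $|Z|-3t$ active duties. A plan is \emph{valid} if the following hold.
\begin{itemize}
\item[(P1)] $|X|=k$, $X$ avoids layer $i$, and $T$ avoids class $i$. The graph $\Lambda$ consists of links of layer $i$, has maximum degree at most two, and has no edge at $Z_0$. The set $\Pi$ consists of one ordinary spoke at each hub of $Z_1$, none of them ending in $X$.
\item[(P2)] Every $F_0$-neighbor of $X$ outside $X$ is saturated.
\item[(P3)] Let $zv$ and $z'v'$ be distinct close spokes with $z,z'\in T$, where $z\ne z'$ or $v'\in X$. If $z\in Z_1$, then $zv$ is a pin. If $z\in Z_0$, then $v$ is in $X$ or is saturated.
\end{itemize}

Name a hub by its class and position, and a vertex by a $k$-bit orbit number and its cell. Then a register can hold any plan. By ignoring ill-formed entries and using a default layer, we let every string encode a plan.

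Validity is a conjunction of $k^{O(1)}$ \emph{tests}, each computed by a circuit whose size is bounded by a fixed polynomial in $k$ \emph{that does not depend on $b$}. One test checks the conditions that refer only to the four lists and the classes. For each layer and pair of classes, a test that knows two shifts checks that the relevant pairs in $\Lambda$ are links. For each vertex orbit, a test that knows its layer and its $h$ shifts checks the elements of $X$ and the pins in that orbit. For (P2) and (P3), use one test for each orbit of ordered edges or of ordered pairs of close spokes. Such a test scans $X$ or $T$. Each entry determines at most one translate of the edge or pair, whose other vertices are found by adding constants and are then looked up in the lists.

We can therefore fix $b$ so that, for any test and any duty, the statement
\begin{equation}\label{program}
\text{``the plan passes the test, and if the duty is active then the flag is true''}
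\end{equation}
is expressed by a set of clauses of at most three literals on the $b$ variables of a unit, using auxiliary variables for the gates. Then fix $a=O(\log k)$ and the shifts so that (G) holds and there are at least as many cells as tests. Give each cell a test, using every test.

Obtain $F$ from $F_0$ by deleting all duty edges and, in each unit, the spare edge of the switch $x_\gamma$ for each clause $\gamma$ used to express \eqref{program} for the unit's test and duty. Let $F^+$ consist of $F$, the hubs and the spokes. It has $k^{O(1)}$ vertices.

\begin{clm}\label{sound}
Every path $H\subseteq F^+$ with both ends in $F$ misses at least $k$ vertices of $F$.
\end{clm}
\begin{pf}
Suppose it misses fewer. An \emph{exit} is a spoke of $H$ or an end of $H$. There are at most $2|Z|+2$ exits. A rod without exits is a subpath of $H$, since otherwise $H$ misses all its inner vertices. If no rod meeting a variable's junction has an exit, then $H$ contains a perfect matching of the junction. This gives the variable a value, which is false if its spare edge was deleted. If the variables of a clause have values and its wires have no exits, then the clause is satisfied, since $H$ contains no cycle. Moreover,
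\begin{equation}\label{pair}
\text{every exit is close to another exit.}
\end{equation}
Otherwise, let $A$ be the union of its rod and the two junctions meeting that rod. Junctions have even order, so an even number of edges of $H\cap F$ leave $A$. But $A$ has exactly one exit, and each vertex of $H\cap F$ has two edges and exits in total. This is impossible.

Call a unit \emph{quiet} if no wire meeting one of its junctions has an exit. Each exit disturbs at most two units. Call a cell \emph{bad} if at least $s$ of its units are not quiet, and let $\beta$ be the number of bad cells. Then $s\beta\le4|Z|+4$, so $(6a+1)\beta<|U|$. By expansion, the other cells induce a graph with a component $U'$ that misses at most $(6a+1)\beta$ cells. Every duty in $U'$ has a quiet unit, and all quiet units in $U'$ hold the same plan. Fix this plan.

Consider an active duty in $U'$. Let $\Omega$ consist of the rods that meet its variables' junctions or lie on wires between two of them. If $\Omega$ had no exit, all units of the duty would hold our plan and satisfy \eqref{program}. The first unit's flag would then be true, although the duty edge was deleted. So $\Omega$ has an exit. \emph{Choose} this exit and another one close to it. Every rod close to a chosen exit belongs to the duty.

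We have chosen at least $2(|Z|-3t-q(6a+1)\beta)$ distinct exits. The wires with an end in a bad cell carry at least $s\beta/2$ exits, and at most $12aq\beta$ of these are chosen. Thus $s\beta/2\le6t+2+O(aq\beta)$, which forces $\beta=0$. Hence $U'=U$, every test is passed, and the plan is valid.

By (P1), the number of chosen exits is now exactly $2|Z\smallsetminus T|+|Z_1|+2$. The only spokes from $T$ to rods of active duties are the link spokes at $Z_1$, one for each such hub. So the chosen exits are precisely these link spokes, two spokes at every hub outside $T$, and both ends of $H$. Every other exit is a spoke at $T$ located outside the active duties. By \eqref{pair}, it is close to another unchosen exit.

A hub of $Z_1$ has exactly one unchosen exit, which is its pin by (P3). So $H$ contains every pin. By (P1) and (P2), edges of $H$ lead from $X$ only to $X\cup Z_0$. If $H$ meets $X$, it therefore contains a subpath $xzv$ with $x\in X$, $z\in Z_0$ and $v\notin X$. The exit $zv$ is close either to $zx$ or to a spoke at another hub of $T$. By (P3), $v$ is saturated, so it has degree three in $H$. This is impossible. Thus $H$ misses all $k$ vertices of $X$, a contradiction.
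\end{pf}

\begin{clm}\label{generic}
Two distinct spokes at one hub that are within distance four are the two spokes of a loop. Two distinct hubs have $O(1)$ pairs of spokes within distance two.
\end{clm}
\begin{pf}
By (G), two such spokes at one hub have the same label. An ordinary label determines the spoke at a given hub, and distinct duty edges are at distance at least five. This gives the first statement.

Now take spokes with labels $\sigma,\sigma'$ at distinct hubs, within distance two. Suppose $\sigma=\sigma'$. If the spokes are ordinary, their ends differ by a nonzero translation. But their rods lie on one wire or belong to one junction, and a nonzero translation fixes neither, as $|U|$ is odd. If they are not ordinary, they belong to a link between hubs of one class, which does not exist. So $\sigma\ne\sigma'$, and by (G) the two hubs determine $(\sigma,\sigma')$. If one of the labels is ordinary, it determines its spoke, and the first statement applies. Otherwise the spokes belong to the unique link between the two hubs in the given layer.
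\end{pf}

\begin{clm}\label{complete}
Let $X\subseteq V(F)$ and $Z_0\subseteq Z$, with $|X|=k\ge|Z_0|$. Then $F^+-Z_0$ has a path whose vertices in $F$ are exactly those outside $X$. Its ends are the ends of a duty edge whose junction avoids $X$.
\end{clm}
\begin{pf}
Let $Y_0$ consist of $X$ and the locations of all spokes at $Z_0$ that are within distance two of $X$ or of a spoke at a different hub of $Z_0$. By Claim~\ref{generic}, $|Y_0|=O(k^2)$. Obtain $Y$ from $Y_0$ by adding the $F_0$-neighbors of $X$, and then all junctions meeting the resulting set. Let $Y^+$ consist of $Y$ and its $F_0$-neighbors. Every vertex of $Y^+$ is close to $Y_0$. Since the two spokes of a loop end in one junction, Claim~\ref{generic} gives:
\begin{equation}\label{closed}
\text{every spoke at $Z_0$ that is close to $Y^+$ ends in $Y$.}
\end{equation}

We place two pins at each vertex of $Y\smallsetminus X$, and one pin at $v\notin Y$ for each $F_0$-edge from $v$ to $Y$. These edges lie in rods. Their number is even, because $Y$ contains an even number of rod ends. So the number of pins is even, and it is $O(k^2)$.

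Starting from $T=Z_0$, choose the pins one at a time, adding their hubs to $T$. Each pin is to be an ordinary spoke at a new hub, none of whose other spokes is close to $Y^+$ or to a spoke at the current $T$. To see that this is possible, consider a candidate with label $\sigma$ at a vertex in cell $u$. Any other spoke of its hub has a label $\sigma'\ne\sigma$, and lies in or next to the cell $u+d_\sigma-d_{\sigma'}$. By (G), each vertex of $Y^+$ excludes at most one $\sigma$. If this spoke is close to a spoke with label $\sigma''$ at a hub with position $w$, then $d_\sigma-d_{\sigma'}+d_{\sigma''}$ differs from $w-u$ in at most three coordinates. By (G), this determines the coefficients of the combination, and that of $d_\sigma$ is positive. So each hub of $T$ excludes $O(1)$ labels. In all, only $O(k^2)$ of the $h$ candidates are excluded.

Let $Z_1$ be the set of hubs of the pins. Condition (P2) holds by construction. Condition (P3) follows from the choice of the pins, the definition of $Y_0$, and \eqref{closed}. Choose a layer $i$ that avoids $Y^+$ and is not the class of a hub in $T$. Pair up $Z_1$, and give each pair two classes of its own that avoid $T$. Join the pair by a path of at most $a+2$ links of layer $i$, whose inner hubs alternate between these two classes. Let $\Lambda$ be the union of these paths. We now have a valid plan.

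Put this plan in every register, and make exactly the flags of active duties true. Set the auxiliary variables to satisfy the clauses expressing \eqref{program}, and make exactly the switches of those clauses false. This satisfies the whole formula. In $F_0$, take all rods and a perfect matching of every junction, following the assignment at the variables. Delete $X$ and all edges at $Y$. Add the pins, and replace the duty edge of each active loop or link by its two spokes. The result is $2$-regular and avoids $Z_0$. It lies in $F^+$, except for the duty edge $e$ of the active terminal.

Choose the matchings of the free junctions to minimize the number of cycles. Then each free junction outside $Y$ lies on a single cycle, since otherwise changing its matching would merge two cycles. Layer $i$ avoids $Y^+$, so its rings and the ends of its duty edges all lie on one cycle $H$. Hence $H$ contains every hub that is used. Any other cycle consists of whole wires and junction edges. If it met a free junction, it would contain all four wires there, hence all rings, and so would meet $H$. So it uses only wires of clauses, and is the cycle of a violated clause. There is no such clause. Thus $H-e$ is the required path.
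\end{pf}

Obtain $G$ from $F^+$ by subdividing every edge of $F$ once. Then $G$ is bipartite with $V(F)$ as one side. By Claim~\ref{sound}, every path in $G$ has at most $2(|F|-k)+1$ vertices.

Let $S$ be a set of $k$ vertices of $G$, and put $Z_0:=S\cap Z$. Choose a $k$-set $X\subseteq V(F)$ that contains $S\cap V(F)$ and an end of each edge subdivided by a vertex of $S$. Take the path from Claim~\ref{complete}, view it in $G$, and extend it at each end by the vertex subdividing the false edge there. It now has $2(|F|-k)+1$ vertices and avoids $S$. Any two longest paths share more than half of $V(F)$, so they all lie in one component. This component has Gallai number greater than $k$.

For cycles, declare that no terminal is ever active. In the proof of Claim~\ref{sound}, the two ends of $H$ and the two exits chosen for the terminal disappear together. So every cycle of $F^+$ misses at least $k$ vertices of $F$. The proof of Claim~\ref{complete} now yields a cycle. Thus the longest cycles of $G$ have $2(|F|-k)$ vertices, and every $k$-set is avoided by one of them. Any two share at least two vertices, so their union is the required $2$-connected graph.
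\end{proof}

Theorems~\ref{Main} and~\ref{Lower} show that the largest Gallai number grows polynomially, but they do not determine its exponent. We have not tried to optimize the constant $c$, and we do not expect $7/16$ to be sharp. The construction relies on hubs of large degree, so it leaves the case of bounded degree open. The rotations in Lemma~\ref{sep} take place in a single path, and we do not know whether an exponent below $1/2$ holds for pairwise intersecting maximum subdivisions of every fixed multigraph.

\begin{thebibliography}{99}
\bibitem{BCPS} M. Buci\'c, M. Christoph, A. Pokrovskiy and R. Steiner, Towards the Lov\'asz conjecture via sublinear expanders, arXiv:2606.09742.
\bibitem{Gal} T. Gallai, Problem 4, in \emph{Theory of Graphs (Tihany, 1966)}, Academic Press, 1968.
\bibitem{Gru} B. Gr\"unbaum, Vertices missed by longest paths or circuits, \emph{J. Combin. Theory Ser. A} 17 (1974), 31--38.
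\bibitem{KR} H. A. Kierstead and E. R. Ren, Improved upper bounds on longest-path and maximal subdivision transversals, arXiv:2305.05045.
\bibitem{LMM} J. A. Long Jr., K. G. Milans and A. Munaro, Sublinear longest path transversals, \emph{SIAM J. Discrete Math.} 35 (2021), 1673--1677.
\bibitem{MZ} J. Ma and Z. Zhao, Linear circumference in vertex-transitive graphs, arXiv:2610.02053.
\bibitem{NSTW} S. Norin, R. Steiner, S. Thomass\'e and P. Wollan, Small hitting sets for longest paths and cycles, arXiv:2505.08634.
\bibitem{PY} C. H. Papadimitriou and M. Yannakakis, Optimization, approximation, and complexity classes, \emph{J. Comput. System Sci.} 43 (1991), 425--440.
\bibitem{Posa} L. P\'osa, Hamiltonian circuits in random graphs, \emph{Discrete Math.} 14 (1976), 359--364.
\bibitem{RS} D. Rautenbach and J.-S. Sereni, Transversals of longest paths and cycles, \emph{SIAM J. Discrete Math.} 28 (2014), 335--341.
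\bibitem{GMX} N. Robertson and P. D. Seymour, Graph minors. X. Obstructions to tree-decomposition, \emph{J. Combin. Theory Ser. B} 52 (1991), 153--190.
\bibitem{Sze} E. Szemer\'edi, On a problem of Davenport and Schinzel, \emph{Acta Arith.} 25 (1974), 213--224.
\bibitem{Wal} H. Walther, \"Uber die Nichtexistenz eines Knotenpunktes, durch den alle l\"angsten Wege eines Graphen gehen, \emph{J. Combin. Theory} 6 (1969), 1--6.
\bibitem{Woo} D. R. Woodall, The binding number of a graph and its Anderson number, \emph{J. Combin. Theory Ser. B} 15 (1973), 225--255.
\bibitem{Zam} T. Zamfirescu, A two-connected planar graph without concurrent longest paths, \emph{J. Combin. Theory Ser. B} 13 (1972), 116--121.
\end{thebibliography}
\end{document}
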